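# Fermi–Pasta–Ulam metastability and recurrence beyond every polynomial time scale

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the FPU chain with $N$ particles, periodic or with fixed ends, in the KdV regime. For almost every smooth long-wave profile, of arbitrary size, we prove that the solution stays within $O(1/N)$ of the corresponding KdV torus up to time $N^A$, for every $A$. Throughout this time the energy remains in the low modes, the motion is asymptotically a pair of KdV waves with corrected frequencies, and FPU recurrences keep occurring. For every smooth profile we obtain metastability up to time $N^{5-\delta}$. The best previous time was $N^4$, for small data.

## 1. Introduction

The FPU chain is
$$\dot r_j=p_{j+1}-p_j,\qquad \dot p_j=V'(r_j)-V'(r_{j-1}),\qquad j\in\mathbb Z/N\mathbb Z,\qquad \sum r_j=\sum p_j=0. \tag{1}$$
Here $V(r)=\frac12r^2+\frac\alpha3r^3+\cdots$ is any polynomial with $\alpha\neq0$. Multiplying $(r,p)$ by a constant, we normalize $\alpha=-1/4$.

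Fermi, Pasta, Ulam and Tsingou [FPU] observed that energy placed in the lowest mode stays in a few low modes and returns. Zabusky and Kruskal [ZK] explained this through the KdV equation, which governs waves of length $N$ and amplitude $N^{-2}$ on the time scale $N^3$. The basic question is how long this explanation remains valid as $N\to\infty$.

### 1.1 Previous results

**KdV approximation.** It was justified on the KdV time scale by Schneider–Wayne [SW] for the infinite chain and by Bambusi–Ponno [BP06] for the periodic chain. Kwak–Yang [KY] treated periodic $H^s$ data, $s>0$, for $|t|\le cN^3$. For the infinite chain, Koch–Liu [KL] and Hong–Jang [HJ] proved low-regularity error bounds that grow exponentially in KdV time. These extend the KdV time scale by a logarithmic factor. Gallone–Ponno–Rink [GPR] showed that the normal form is integrable at the next order.

**Metastability.** Bambusi–Maspero [BM] proved exponential localization of the mode energies up to time $N^4$, for small rescaled data. The 2026 survey [BCM] records this as the longest proven lifetime of the FPU packet. Bambusi–Ponno [BP26] have since treated all small total energies $E$, for times slightly shorter than $E^{-1}$. In the KdV regime $E\asymp N^{-3}$. The KAM and Nekhoroshev theorems for fixed $N$ [R, HK] are not uniform in $N$.

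**Perturbed KdV equations.** For related persistence and stability results near zero or near finite-gap tori, see [BeG, BKM, KM, Hu].

### 1.2 Setting

Let $\mathbb T=\mathbb R/\mathbb Z$ and $h=1/N$. Let $H_0^s$ be the Sobolev space of real mean-zero functions, with norm $\|\cdot\|_s$. Sobolev indices are integers. Fourier truncations are written $u_{\le K}$ and $u_{>K}$.

Let $\mathsf r,\mathsf p$ be the real trigonometric polynomials of degree at most $N/2$ and of least $L^2$ norm such that
$$r_j=h^2\,\mathsf r\big(h(j+\tfrac12)\big),\qquad p_j=h^2\,\mathsf p(hj).$$
We describe the chain by $u^N=(u^+,u^-)=\frac12(\mathsf r-\mathsf p,\ \mathsf r+\mathsf p)$, and treat two cases together.

- **Periodic chain.** Put $\mathcal H^s=H_0^s\times H_0^s$ and $\mathbb I=\mathbb Z\setminus\{0\}$.
- **Fixed ends**, with $N/2$ springs, as in [FPU]. Odd reflection of the displacements gives solutions of (1) with $u^-(x)=u^+(-x)$. Let $\mathcal H^s$ be this subspace and $\mathbb I=\{1,2,\dots\}$.

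We use the following facts about KdV [KP03]; see also [KMo].

**(K1)** There is a map $\Phi:q\mapsto(z_n)_{n\ge1}$ which, for each $s\ge0$, is a real-analytic diffeomorphism of $H_0^s$ onto the complex sequences with $\sum n^{2s+1}|z_n|^2<\infty$. It is canonical for the Gardner structure, in which $F$ generates $q_t=\partial_x\nabla F$. The action $I_n=|z_n|^2/2$ generates $z_n\mapsto e^{it}z_n$. It depends only on the discriminant of $-\partial_x^2+q$.

**(K2)** One has $\frac12\int q^2=\sum2\pi nI_n$. The Hamiltonian $H=\int(\frac12q_x^2+q^3)$ is a function of the actions. Thus $q_t=-q_{xxx}+6qq_x$ becomes $\dot z_n=i\omega_nz_n$, with $\omega_n=\partial H/\partial I_n$. The map $q\mapsto(n^{-3}\omega_n)_n$ is real-analytic from $H_0^1$ to $\ell^\infty$.

For $u\in\mathcal H^s$ and $n\geq1$, set $z_n(u)=z_n(u^+)$, $z_{-n}(u)=\overline{z_n(u^-)}$ and $\omega_{\pm n}(u)=\omega_n(u^\pm)$. Then $(z_n)_{n\in\mathbb I}$ are coordinates on $\mathcal H^s$. For $\theta\in(\mathbb R/2\pi\mathbb Z)^{\mathbb I}$, let $\theta\cdot u$ have coordinates $e^{i\theta_n}z_n(u)$.

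The orbit $\mathcal T$ of a smooth profile $u_0$ is its *KdV torus*. It is compact in every $\mathcal H^s$. Write $d_s(u)$ for the $\mathcal H^s$ distance from $u$ to $\mathcal T$.

For finitely supported $\ell\in\mathbb Z^{\mathbb I}$, put $W(\ell)=\prod_n(1+|n\ell_n|)$. Then $\sum_\ell W(\ell)^{-2}<\infty$. In analogy with [B05], we call $u_0$ **Diophantine** if there are $\gamma>0$ and $\nu\in\mathbb N$ such that
$$|\ell\cdot\omega(u_0)|\ge\gamma\,W(\ell)^{-\nu}\qquad\text{for all }\ell\ne0 .$$

### 1.3 New results

**Theorem 1.** *Let $u_0$ be smooth and Diophantine, and let $A,k\in\mathbb N$. There are $S,C,N_0$ with the following properties. Suppose $N\ge N_0$ and*
$$\|u^N(0)-u_0\|_S\le1/N. \tag{2}$$

*(a) The solution of (1) satisfies $d_k(u^N(t))\le C/N$ for $|t|\le N^A$.*

*(b) For any sequence of such solutions there are numbers $\omega_n^N$, with $\omega_n^N\to\omega_n(u_0)$ for each $n$, such that*
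$$\sup_{|t|\le N^A}\|u^N(t)-\theta^N(t)\cdot u_0\|_k\to0,\qquad \theta_n^N(t)=-\frac{2\pi|n|\,t}{N}+\frac{\omega^N_n\,t}{24N^3}.$$

With $\omega_n(u_0)$ in place of $\omega_n^N$, the function $\theta^N(t)\cdot u_0$ is the usual pair of counter-propagating KdV waves. Condition (2) holds for large $N$ if $u^N(0)$ is the truncation of $u_0$ to $|n|<N/2$.

**Theorem 2.** *Let $q_*$ be real-analytic with mean zero, let $\sigma>0$, and let*
$$q=q_*+\sigma\sum_{n\ge1}e^{-2\sqrt n}\,(g_n\cos2\pi nx+g_n'\sin2\pi nx), \tag{3}$$
*where $g_n,g_n'$ are independent standard Gaussians. For fixed ends, take $u_0^+=q$. For the periodic chain, take $u_0^+,u_0^-$ independent, each of the form (3). Then $u_0$ is almost surely Diophantine.*

In particular, Theorem 1 applies almost surely to the original datum $q_*=c\cos2\pi x$, for any $c$, after adding arbitrarily weak noise. Without any genericity we have the following.

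**Theorem 3.** *Let $u_0$ be any smooth profile, $k\in\mathbb N$ and $0<\kappa\le1$. There are $S,C,N_0$ such that $N\ge N_0$ and (2) imply $d_k(u^N(t))\le CN^{-\kappa}$ for $|t|\le N^{5-2\kappa}$.*

**Corollary 4.** *In the setting of Theorem 1, the following hold for large $N$.*

*(i) The harmonic energy of the $n$-th mode is at most $CN^{-3}n^{-2k}$, for $1\le n\le N/2$ and $|t|\le N^A$. The total energy is comparable to $N^{-3}$.*

*(ii) For each $\eta>0$ there is $L$, independent of $N$, such that every interval of length $LN^3$ in $[-N^A,N^A]$ contains a time $t$ with $\|u^N(t)-u^N(0)\|_k<\eta$.*

These results concern smooth data in the KdV regime, not the thermodynamic limit. We do not decide whether an exact single-mode datum is Diophantine; such data are covered by Theorem 3.

**Plan and credits.** Section 2 builds almost conserved quantities near $\mathcal T$, with a loss of derivatives. It uses the classical device of removing secular terms by reversibility. Section 3 recovers the lost derivatives by showing that the number of high-frequency phonons is almost conserved. The role of the third largest index there comes from [BG], and separation of high frequencies is used as in [B99]. Section 4 combines the two estimates. Sections 5 and 6 prove Theorem 2. The finite-gap calculus in Section 5 is in the spirit of the nondegeneracy and concavity results of Krichever, Bikbaev–Kuksin and Korotyaev–Kuksin [BK, KK], but we need a quantitative bound uniform in the number of gaps.

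## 2. Almost conserved quantities near a KdV torus

### 2.1 Expansion of the equation

Set
$$\tau=\frac tN,\qquad\varepsilon=\frac{h^2}{24},\qquad \nabla_hg(x)=\frac{g(x+h/2)-g(x-h/2)}h,\qquad\varphi(y)=h^{-2}V'(h^2y)-y.$$
On the Fourier modes $|n|<N/2$, equation (1) reads
$$\partial_\tau u^\pm=\mp\nabla_h\Big(u^\pm+\tfrac12\mathcal J\varphi(u^++u^-)\Big), \tag{4}$$
where $\mathcal J$ is trigonometric interpolation from the points $h(j+\frac12)$.

Omit $\mathcal J$ and expand the right side as $\sum_j\varepsilon^jX_j(u)$. For $s\geq1$, each $X_j:\mathcal H^{s+2j+1}\to\mathcal H^s$ is a polynomial map, and
$$X_0(u)^\pm=\mp u_x^\pm,\qquad X_1(u)^\pm=\pm\partial_x\big(-u^\pm_{xx}+3(u^++u^-)^2\big).$$
Truncating at $j=M$ leaves an error $O(\varepsilon^{M+1})$ in $\mathcal H^s$, on bounded subsets of $\mathcal H^{s+2M+3}$. Fix $M\geq2$ and put
$$\mathcal X=\varepsilon^{-1}\sum_{j=0}^M\varepsilon^jX_j .$$
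Vector fields act on functions by $Xf=df[X]$.

The flow of $X_0$ has period one. Since $u^\pm$ have mean zero, the average $\bar X_1=\int_0^1e^{-\tau X_0}X_1(e^{\tau X_0}\,\cdot)\,d\tau$ is
$$\bar X_1(u)^\pm=\pm(-u^\pm_{xxx}+6u^\pm u_x^\pm).$$
By (K2), $X_0$ is the field $\dot z_n=-2\pi i|n|z_n$, and $\bar X_1$ is the field $\dot z_n=i\omega_n(u)z_n$. Let $\mathcal L$ be the field $\dot z_n=i\omega_n(u_0)z_n$.

### 2.2 Analytic functions near the torus

Fix a real Banach space $E$ and $s\ge1$. Let $\mathcal A_s^w$ consist of the $E$-valued maps that are real-analytic near $\mathcal T$ in $\mathcal H^s$ and whose derivatives of order less than $w$ vanish on $\mathcal T$. For $w\le0$ there is no vanishing condition.

By compactness, such a map extends to a bounded holomorphic map on a complex neighborhood of $\mathcal T$ of positive radius. For $w\geq0$ it is $O(d_s^w)$. Its Fourier coefficients with respect to Haar measure,
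$$f_\ell(u)=\int e^{-i\ell\cdot\theta}f(\theta\cdot u)\,d\theta,$$
vanish on $\mathcal T$ to the same order.

**Lemma 5.** *Let $f\in\mathcal A_s^0$ and $b\in\mathbb N$. On some complex neighborhood of $\mathcal T$ in $\mathcal H^{s+b+2}$, one has $\sum_\ell W(\ell)^b\sup\|f_\ell\|<\infty$ and $f=\sum f_\ell$.*

*Proof.* Complexify $(z,\bar z)$ to $(z,\zeta)$. Take a point within $\delta$ of $\mathcal T$ in the norm of index $s+b+2$. Multiply finitely many pairs $(z_n,\zeta_n)$ by $(e^{y_n},e^{-y_n})$, where $y_n$ is real and $e^{|y_n|}\le1+\delta|n|^{b+2}$. This moves the point by $O(\delta)$ in the norm of index $s$.

For small $\delta$ we may therefore shift the contours defining $f_\ell$. We obtain
$$\|f_\ell\|\le C\prod_n(1+\delta|n|^{b+2})^{-|\ell_n|}.$$
The weighted sum is then at most
$$C\prod_n\Big(1+2\sum_{j\ge1}(1+|n|j)^b(1+\delta|n|^{b+2})^{-j}\Big)=C\prod_n\big(1+O(n^{-2})\big)<\infty.$$
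Fourier inversion on the compact group gives $f=\sum f_\ell$. ∎

Write $\langle f\rangle=f_0$, and call $f$ *invariant* if $f=\langle f\rangle$. Let $\Pi f$ be the average of $f$ along the flow of $X_0$. It is the sum of the $f_\ell$ with $\sum|n|\ell_n=0$.

By Lemma 5, dividing Fourier coefficients defines $X_0^{-1}f$ when $\Pi f=0$. If $u_0$ is Diophantine, it also defines $\mathcal L^{-1}f$ when $\langle f\rangle=0$. These operations preserve the order of vanishing.

**Every operation in this section increases the Sobolev index by an amount independent of $s$, $E$ and $f$.** We therefore omit that index. We have
$$X_j\mathcal A^w\subset\mathcal A^{w-1},\qquad(\bar X_1-\mathcal L)\mathcal A^w\subset\mathcal A^{w+1},\qquad \Pi X_1f=\bar X_1f\quad\text{if }X_0f\text{ is constant}. \tag{5}$$
The first statement is clear. The second follows from Lemma 5, (K2) and
$$(\bar X_1-\mathcal L)f=\sum_\ell i\,\ell\cdot\big(\omega(u)-\omega(u_0)\big)f_\ell.$$
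The third holds because $df$ is then invariant under the flow of $X_0$.

Let $\mathcal Ru(x)=u(-x)$. Call $f$ *even* or *odd* if $f\circ\mathcal R=f$ or $-f$. The map $\mathcal R$ reverses every $X_j$. It preserves the actions and reverses the Gardner structure. Hence $\mathcal Ru$ lies on the torus of $u$, and $\mathcal R(\theta\cdot u)=(-\theta)\cdot\mathcal Ru$. Consequently:

- invariant functions are even, and odd functions have $\langle f\rangle=0$;
- $\Pi$ preserves parity;
- $X_j$, $\bar X_1$, $\mathcal L$, $X_0^{-1}$ and $\mathcal L^{-1}$ reverse parity.

### 2.3 Actions and angles to all orders

Let $\mathcal F^w$ be the space of polynomials $\sum_j\varepsilon^jf^{(j)}$ with $f^{(j)}\in\mathcal A^{w-3j}$. Thus $\varepsilon\mathcal F^w\subset\mathcal F^{w+3}$.

**Lemma 6.** *Let $u_0$ be Diophantine. For $G\in\mathcal F^w$ with $\langle G\rangle=0$, there are $\mathcal SG\in\mathcal F^w$ and $\mathcal EG\in\mathcal F^{w+1}$ such that $\mathcal X\mathcal SG=G-\mathcal EG$. If $G$ is odd, so is $\mathcal EG$.*

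*Proof.* Put
$$F_0=\mathcal L^{-1}\Pi G\in\mathcal F^w,\qquad F_1=X_0^{-1}(1-\Pi)(G-X_1F_0)\in\mathcal F^{w-1},\qquad\mathcal SG=F_0+\varepsilon F_1.$$
Since $X_0F_0=0$, we have $\mathcal X\mathcal SG=X_1F_0+X_0F_1$ modulo $\varepsilon\mathcal F^{w-2}\subset\mathcal F^{w+1}$. By (5),
$$X_1F_0+X_0F_1=\bar X_1F_0+(1-\Pi)G=G+(\bar X_1-\mathcal L)F_0\in G+\mathcal F^{w+1}.$$
If $G$ is odd, then $\mathcal SG$ is even, so $\mathcal EG$ is odd. ∎

**Proposition 7.** *Let $u_0$ be Diophantine.*

*(a) For invariant $f\in\mathcal F^w$, $w\ge0$, there is $\tilde f\in f+\varepsilon\mathcal F^{w-2}$ with $\mathcal X\tilde f\in\mathcal F^M$.*

*(b) If $z_n(u_0)\ne0$, there are real-valued $\psi,\beta\in\mathcal F^1$ such that, modulo $\mathcal F^M$,*
$$\mathcal X(\arg z_n+\psi)\equiv-2\pi|n|\varepsilon^{-1}+\omega_n(u_0)+\beta,\qquad\mathcal X\beta\equiv0.$$

*The total loss of derivatives depends only on $M$ and $\nu$.*

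*Proof.* (a) We have $X_0f=0$ and $\Pi X_1f=\bar X_1f=0$. Hence
$$f^\sharp=f-\varepsilon X_0^{-1}X_1f\quad\text{satisfies}\quad\mathcal Xf^\sharp=\varepsilon G,\qquad G\in\mathcal F^{w-2}\text{ odd}. \tag{6}$$
This step does not use the Diophantine condition. Every $\mathcal E^jG$ is odd, so it has zero average and Lemma 6 can be iterated. Set
$$\tilde f=f^\sharp-\varepsilon\sum_{j=0}^{M-1}\mathcal S\mathcal E^jG.$$
Then $\mathcal X\tilde f=\varepsilon\mathcal E^MG\in\mathcal F^M$.

(b) The differential of $\arg z_n$ is single-valued and analytic near $\mathcal T$. Also $X_0\arg z_n=-2\pi|n|$ and $\Pi X_1\arg z_n=\omega_n$. Start with $\beta=0$ and $\psi=-\varepsilon X_0^{-1}(1-\Pi)X_1\arg z_n$. The error in the first congruence then lies in $\mathcal F^1$.

Suppose the error is $G\in\mathcal F^w$, $w\geq1$. Replace $\psi$ by $\psi-\mathcal S(G-\langle G\rangle)$ and $\beta$ by $\beta+\widetilde{\langle G\rangle}$. The second congruence is preserved. The new error is
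$$\mathcal E(G-\langle G\rangle)+\langle G\rangle-\widetilde{\langle G\rangle}\in\mathcal F^{w+1}.$$
Repeat until $w=M$. ∎

## 3. A barrier against transfer to high modes

In this section we work with the exact lattice equation. Indices $n$ are nonzero residues modulo $N$, and $|n|$ is the distance from $n$ to $N\mathbb Z$. Put
$$\Omega_n=2N\sin(\pi|n|/N)\in[4|n|,2\pi|n|].$$
Write $y_j=h^{-2}r_j=\sum_n\hat y_ne^{2\pi inj/N}$, and define
$$a_n=(2\Omega_n)^{-1/2}\big(\hat y_n+i\Omega_n^{-1}\partial_\tau\hat y_n\big).$$
Then $\hat y_n=(\Omega_n/2)^{1/2}(a_n+\bar a_{-n})$, and
$$|n|\big(|a_n|^2+|a_{-n}|^2\big)\asymp|\hat u^+(n)|^2+|\hat u^-(n)|^2. \tag{7}$$
Equation (1) becomes $i\partial_\tau a_n=\partial\mathsf H/\partial\bar a_n$, where
$$\mathsf H=\mathsf H_2+\frac1N\sum_j\big(h^{-4}V(h^2y_j)-\tfrac12y_j^2\big),\qquad\mathsf H_2=\sum\Omega_n|a_n|^2.$$
Define
$$\mathcal N_K=\sum_{|n|>K}|a_n|^2,\qquad\|a\|_*^2=\sum_n\min(|n|,\sqrt N)^{2S+1}|a_n|^2.$$

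**Proposition 8.** *Given $S\ge2$ and $R>0$, there are $C,K_0$, independent of $N$, with the following property. If $\|a(\tau)\|_*\le R$ on $[0,T]$ and $K_0\le K\le\sqrt N$, then on $[0,T]$*
$$K^{2S+1}|\mathcal N_K(\tau)-\mathcal N_K(0)|\le C\big(K^{-1/2}+TK^{-(S-1)/2}\big).$$

*Proof.* Write $a^+=a$ and $a^-=\bar a$. All monomials below have the form
$$a_{n_1}^{\sigma_1}\cdots a_{n_m}^{\sigma_m},\qquad\sum\sigma_in_i\equiv0\pmod N,\qquad|n_1|\ge|n_2|\ge\cdots.$$
In particular $|n_2|\ge|n_1|/m$. Constants may depend on the degree, but not on $K$ or $N$.

Call a monomial of degree $m\geq3$ *active* if $|n_3|\le K^{1/2}$ and it does not Poisson commute with $\mathcal N_K$. The latter means that $\sum_{|n_i|>K}\sigma_i\ne0$.

**Step 1: divisors.** We claim that for large $K$ every active monomial satisfies
$$\Big|\sum\sigma_i\Omega_{n_i}\Big|\ge ch^2|n_1|^2. \tag{8}$$
We have $|n_1|>K$ and $|n_1|-|n_2|\le mK^{1/2}$. If $\sigma_1=\sigma_2$, the left side is at least $|n_1|$, which suffices.

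If $\sigma_1=-\sigma_2$, then $|n_2|\le K<|n_1|$. Write $\Omega_n=2\pi|n|-\phi(|n|)$, where $\phi'(x)=2\pi(1-\cos\pi hx)\asymp h^2x^2$. Then
$$ch^2K^2\le\phi(|n_1|)-\phi(|n_2|)\le Ch^2K^{5/2}\le Ch^{3/4},\qquad\sum_{i\ge3}\phi(|n_i|)\le Ch^2K^{3/2}.$$
So $\sum\sigma_i\Omega_{n_i}$ has distance at least $c'h^2K^2$ from $2\pi\mathbb Z$. This proves (8).

**Step 2: two classes of formal series.** Let $\mathcal C$ consist of the series whose coefficients in degree $m\ge2$ are $O(K^{-(m-2)/2})$. Let $\mathcal P$ consist of the series starting in degree three whose coefficients are $O(h^2|n_1|^{3/2}K^{-(m-3)/2})$.

Clearly $\mathcal N_K\in\mathcal C$. The degree-$m$ coefficients of $\mathsf H-\mathsf H_2$ are $O(h^{2m-4}|n_1|^{m/2})$, so $\mathsf H-\mathsf H_2\in\mathcal P$.

Momentum conservation has two consequences for Poisson brackets. First, a given monomial arises from boundedly many pairs of monomials: once its factors are divided between the two, the contracted index is determined. Second, a contracted factor of index $n$ is replaced by factors of which at least one has index of size at least $c|n|$. Thus bracketing decreases each of $|n_1|,|n_2|,|n_3|$ by at most a constant factor. It follows that
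$$\{\mathcal C,\mathcal C\}\subset\mathcal C,\qquad\{\mathcal C,\mathcal P\}\subset\mathcal P.$$

**Step 3: normal form.** Let $m_*=5S+3$. For $m=3,\dots,m_*$ in turn, choose a homogeneous $\chi_m$ so that $\{\chi_m,\mathsf H_2\}$ cancels the active terms of degree $m$. Then apply the formal automorphism $\exp\{\chi_m,\cdot\}$. By (8), the coefficients of $\chi_m$ are $O(|n_1|^{-1/2}K^{-(m-3)/2})$ with $|n_1|>K$. Hence $\chi_m\in\mathcal C$, and the transformed Hamiltonian stays in $\mathsf H_2+\mathcal P$.

The composition $U$ of these automorphisms satisfies $U\mathsf H=\mathsf H_2+Z$, where $Z\in\mathcal P$ has no active monomial of degree at most $m_*$. Let $\tilde{\mathcal N}$ be the part of $U^{-1}\mathcal N_K$ of degree at most $m_*$. It has three properties.

- The coefficients of $\tilde{\mathcal N}-\mathcal N_K$ are $O(K^{-1/2})$, and its monomials have $|n_2|\ge cK$.
- Through degree $m_*$, the polynomial $\{\tilde{\mathcal N},\mathsf H\}$ agrees with $U^{-1}\{\mathcal N_K,Z\}$. These terms have bounded coefficients, $|n_2|\ge cK$ and $|n_3|\ge cK^{1/2}$.
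- The remaining terms of $\{\tilde{\mathcal N},\mathsf H\}$ come from $\{\tilde{\mathcal N},\mathsf H-\mathsf H_2\}\in\mathcal P$. They have bounded degree and coefficients $O(K^{-(5S+1)/2})$.

**Step 4: estimates.** For $1\le Q\le\sqrt N$, the bound $\|a\|_*\le R$ gives
$$\sum_{|n|\ge Q}|a_n|^2\le CQ^{-2S-1},\qquad\sum_{|n|\ge Q}|a_n|\le CQ^{1-S}.$$
Apply Young's inequality, with the two highest factors in $\ell^2$ and the others in $\ell^1$. We obtain
$$|\tilde{\mathcal N}-\mathcal N_K|\le CK^{-2S-1}K^{-1/2},\qquad|\{\tilde{\mathcal N},\mathsf H\}|\le CK^{-2S-1}K^{-(S-1)/2}.$$
Integration in time finishes the proof. ∎

## 4. Proofs of Theorems 1 and 3

For Theorem 1, put $\kappa=1$ and $T=N^A$. For Theorem 3, put $A=4$ and $T=N^{4-2\kappa}$. We treat $0\le\tau\le T$; negative times are identical.

Choose the parameters in the following order.

1. Let $M=6A+6$.
2. Let $D\ge2M+3$ bound the loss of derivatives in Proposition 7. For Theorem 3 it need only bound the loss in (6).
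3. Let $K_1=N^{\kappa/(4D)}$ and $K_2=\sqrt N$.
4. Let $S\ge2k+3$ be so large that $s:=S-2D\ge k$ and $N^AK_1^{-(S-1)/2}\to0$.

This order is legitimate because $D$ does not depend on $s$.

Write $u=u^N$ and $v=u_{\le K_2}$. By (7), we can fix $R$ so that, for all $K$ and $N$,
$$\|u_{\le K}\|_S\le1+\sup_{\mathcal T}\|\cdot\|_S\quad\Longrightarrow\quad\sum_{|n|\le K}|n|^{2S+1}|a_n|^2\le R^2/4. \tag{9}$$
Consider the maximal interval in $[0,T]$, starting at $0$, on which
$$\|a\|_*\le R,\qquad d_s(v)\le h^{2\kappa/3}. \tag{10}$$
For large $N$, both inequalities are strict at $\tau=0$, and $\|v(0)-u_0\|_S\le2h$. We now improve both.

**Step 1: $v$ is an approximate solution.** By (7) and (10),
$$\|v\|_S\le C,\qquad\|u-v\|_0\le CK_2^{1/2-S},\qquad\|u-v\|_k\le Ch. \tag{11}$$
In particular $u$ is uniformly bounded. We claim that
$$\|\partial_\tau v-\varepsilon\mathcal X(v)\|_{s+D}\le Ch^M. \tag{12}$$

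Project (4) onto $|n|\le K_2$. Replacing $u$ by $v$ inside $\varphi$ costs at most $CK_2^{s+D+1}\|u-v\|_0\le CK_2^{3/2-D}$. The trigonometric polynomial $\varphi(v^++v^-)$ has degree less than $N/2$, so $\mathcal J$ acts on it as the identity. It is bounded in $H^S$, so removing the projection costs at most $CK_2^{1-D}$. Truncating the expansion costs $O(\varepsilon^{M+1})$. Since $D\ge2M+3$, (12) follows.

**Step 2: the actions.** Interpolating between (10) and (11) gives $d_{s+D}(v)\le Ch^{\kappa/3}$. So, for large $N$, $v$ lies where the functions of Section 2 are defined and have bounded derivatives.

Regard $I=(I_n)_{n\in\mathbb I}$ as an invariant element of $\mathcal A_s^0$, with values in the space $E$ with norm $\sum|n|^{2s+1}|I_n|$.

In the setting of Theorem 1, elements of $\mathcal F^M$ are $O(h^{M/3})$ along $v$. Proposition 7(a) and (12) give
$$\Big\|\frac d{d\tau}\tilde I(v)\Big\|_E\le Ch^{2A+2},\qquad\|\tilde I(v)-I(v)\|_E\le Ch^2.$$
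In the setting of Theorem 3, (6) and (12) give
$$\Big\|\frac d{d\tau}I^\sharp(v)\Big\|_E\le Ch^4,\qquad\|I^\sharp(v)-I(v)\|_E\le Ch^2.$$
In both cases $\|I(v(\tau))-I(v(0))\|_E\le Ch^{2\kappa}$. Since $(x-y)^2\le|x^2-y^2|$ for $x,y\ge0$, and $\|v(0)-u_0\|_s\leq Ch$, we get
$$\sum_n|n|^{2s+1}\big(|z_n(v(\tau))|-|z_n(u_0)|\big)^2\le Ch^{2\kappa}. \tag{13}$$
The inverse coordinate map is Lipschitz near the torus. Hence $d_s(v)\le Ch^\kappa$, which improves the second bound in (10).

**Step 3: the high norm.** By Step 2,
$$\|u_{\le K_1}\|_S\le\sup_{\mathcal T}\|\cdot\|_S+CK_1^{2D}h^\kappa=\sup_{\mathcal T}\|\cdot\|_S+Ch^{\kappa/2}.$$
By (9), the modes $|n|\le K_1$ contribute at most $R^2/4$ to $\|a\|_*^2$.

The other modes contribute at most $C\sum_KK^{2S+1}\mathcal N_K(\tau)$, where $K$ runs over the numbers $2^{-j}K_2\ge K_1/2$, $j\geq0$. By Proposition 8 this is at most
$$C\Big(\|u(0)_{>K_1/2}\|_S^2+K_1^{-1/2}+N^AK_1^{-(S-1)/2}\Big),$$
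which tends to zero by (2) and the choice of $S$. This improves the first bound in (10).

Therefore the solution exists and satisfies (10) on all of $[0,T]$. Step 2 and (11) give $d_k(u)\le Ch^\kappa$. This proves Theorem 1(a) and Theorem 3.

**Step 4: the angles.** Fix $n$ with $z_n(u_0)\ne0$, and take $\psi,\beta$ from Proposition 7(b). Both are $O(h^{1/3})$ along $v$. By (12),
$$\beta(v(\tau))=\beta(v(0))+O(h^{A+2}).$$
Set $\omega_n^N=\omega_n(u_0)+\beta(v(0))$. Integrating the first congruence of Proposition 7(b) gives, uniformly on $[0,T]$,
$$\arg z_n(v(\tau))=\arg z_n(u_0)+\tau\big(-2\pi|n|+\varepsilon\omega_n^N\big)+o(1).$$
If $z_n(u_0)=0$, set $\omega^N_n=\omega_n(u_0)$. By (13) and dominated convergence,
$$\sup_{0\le\tau\le T}\ \sum_n|n|^{2s+1}\big|z_n(v(\tau))-e^{i\theta_n^N(N\tau)}z_n(u_0)\big|^2\to0.$$
With (11), this proves Theorem 1(b). ∎

*Proof of Corollary 4.* The energy of mode $n$ is comparable to $N^{-3}(|\hat u^+(n)|^2+|\hat u^-(n)|^2)$, and a Diophantine profile is nonzero. So (i) follows from Theorem 1(a).

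For (ii), choose a finite set $F\subset\mathbb I$ and $\delta>0$ such that $\|\theta\cdot u_0-u_0\|_k<\eta/2$ whenever $|\theta_n|<3\delta$ modulo $2\pi$ for all $n\in F$. The numbers $\omega_n(u_0)$, $n\in F$, are rationally independent. Hence there is $L_0$ such that every orbit segment of length $L_0$ of their linear flow enters the $\delta$-neighborhood of zero. For large $N$ the same holds for the frequencies $\omega_n^N$, with $2\delta$ in place of $\delta$.

Round the corresponding time $t$ to a multiple of $N$. The terms $2\pi|n|t/N$ then vanish modulo $2\pi$, and the remaining phases with $n\in F$ change by $O(N^{-2})$. Theorem 1(b) gives (ii) with $L=24L_0+1$. ∎

## 5. Quantitative nondegeneracy of the KdV frequencies

We now consider a single KdV equation. In this section the implicit constants are uniform on compact subsets of $H_0^1$. They do not depend on $\ell$ or on the number of open gaps.

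**Proposition 9.** *Suppose all actions of $q$ are positive. If $\ell\ne0$ has $d$ nonzero entries, then*
$$\|\nabla(\ell\cdot\omega)(q)\|_{-1}\gtrsim W(\ell)^{-31}\min_{n\le3d}I_n^2 .$$

The truncations $(z_1,\dots,z_g,0,\dots)$ of points of a compact set form a relatively compact set. By continuity, it therefore suffices to prove the bound when $I_1,\dots,I_g>0$ and all other actions vanish, for $g\ge\max(3d,\max\operatorname{supp}\ell)$.

### 5.1 The Hessian of $H$

We recall standard facts about Hill's operator $-\partial_x^2+q$ [KP03, MO]. Let $\Delta(\lambda)$ be its discriminant, and let dots denote $\lambda$-derivatives.

The real set $\{|\Delta|\ge2\}$ consists of $(-\infty,\lambda_0]$ and disjoint intervals $G_n=[\lambda_n^-,\lambda_n^+]$. Their endpoints are continuous in $q$, and $\lambda_n^\pm=\pi^2n^2+O(1)$. So points of $G_n$ and $G_m$, $n\ne m$, are at distance $\asymp|n^2-m^2|$. The zeros of $\dot\Delta$ are simple, with exactly one, $\mu_n$, in each $G_n$. With $y=\operatorname{arccosh}|\Delta/2|$,
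$$I_n=\frac2\pi\int_{G_n}y\,d\lambda.$$

In our finite-gap case $\Delta=2\cos P$, where the quasi-momentum $P$ is holomorphic off $(-\infty,\lambda_0]\cup G_1\cup\dots\cup G_g$. It satisfies $P(\lambda\pm i0)=\pi n\pm iy$ on $G_n$, and
$$\dot P=\frac1{2\sqrt{\lambda-\lambda_0}}\prod_{m\le g}\frac{\lambda-\mu_m}{\sqrt{(\lambda-\lambda_m^-)(\lambda-\lambda_m^+)}}. \tag{14}$$
At infinity it has the convergent expansion
$$P=\lambda^{1/2}-\frac{\pi\sum nI_n}{2}\,\lambda^{-3/2}-\frac H{16}\,\lambda^{-5/2}+O(\lambda^{-7/2}). \tag{15}$$

On $G_n$, the factor in (14) with index $m\ne n$ has logarithm $O(|n^2-m^2|^{-1})$. Hence
$$\dot y=\frac{(\mu_n-\lambda)\,\chi_n(\lambda)}{\sqrt{(\lambda_n^+-\lambda)(\lambda-\lambda_n^-)}}\quad\text{on }G_n,\qquad\chi_n\asymp\frac1n. \tag{16}$$
Since $I_n=\frac2\pi\int_{G_n}(\mu_n-\lambda)\dot y\,d\lambda$, this gives
$$I_n\asymp|G_n|^2/n\lesssim1,\qquad\ddot y(\mu_n)^2\gtrsim n^{-2}|G_n|^{-2}. \tag{17}$$

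Define the $g\times g$ matrix $B_{nm}=\frac2\pi\int_{G_n}\dot y\,(\mu_m-\lambda)^{-1}d\lambda$. By (16) and integration by parts,
$$B_{nn}\asymp\frac1n,\qquad -B_{nm}=\frac2\pi\int_{G_n}\frac{y\,d\lambda}{(\lambda-\mu_m)^2}\asymp\frac{I_n}{(n^2-m^2)^2}\quad(n\ne m). \tag{18}$$
Let $H''$ be the Hessian of $H$ in the variables $I_1,\dots,I_g$.

**Lemma 10.** *The matrix $B$ is invertible, and for $\rho,\rho'\in\mathbb R^g$,*
$$\sum_m|\rho_m|\le\pi\sum_nn|(B\rho)_n|, \tag{19}$$
$$H''(B\rho,B\rho')=-\sum_mc_m\rho_m\rho_m',\qquad\text{where } c_m\gtrsim m^{-2}. \tag{20}$$

*Proof.* For $\xi\in\mathbb R^g$, let $\partial_\xi=\sum\xi_n\partial_{I_n}$ and $R_\xi=\partial_\xi\Delta/\dot\Delta=\partial_\xi P/\dot P$. For $n>g$, differentiating $\Delta(\mu_n)=\pm2$ gives $\partial_\xi\Delta(\mu_n)=0$. By (15), $R_\xi=O(1/\lambda)$. Hence
$$R_\xi=\sum_{m\le g}\frac{\rho_m}{\mu_m-\lambda}$$
for some $\rho$ depending linearly on $\xi$.

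Let $\oint_n$ denote integration counterclockwise around $G_n$. Differentiating $I_n=\frac i\pi\oint_nP\,d\lambda$ gives
$$\xi_n=\frac i\pi\oint_nR_\xi\dot P\,d\lambda=(B\rho)_n.$$
Thus $B$ is invertible. Comparing coefficients of $\lambda^{-3/2}$ in $\partial_\xi P=R_\xi\dot P$ gives $\pi\sum n\xi_n=\sum\rho_m$. Therefore $\pi\sum_nnB_{nm}=1$ for every $m$. The off-diagonal entries of $B$ are negative, so (19) follows from the triangle inequality.

Let $e=B^{-1}I$. Then $\sum|e_m|\le\pi\sum nI_n=\sum e_m$, so all $e_m\ge0$. It follows that $B_{mm}e_m\ge I_m$, that is,
$$e_m\gtrsim mI_m. \tag{21}$$

Put
$$\Lambda=\lambda+\sum_m\frac{e_m}{\mu_m-\lambda},\qquad Q=\int_{\lambda_0}^\lambda\Lambda\dot P\,d\lambda.$$
We have $\frac i\pi\oint_n\Lambda\dot P\,d\lambda=-I_n+I_n=0$. So $Q$ is single-valued on the domain of $P$, and $Q(\lambda_n^-)=Q(\lambda_n^+)=:Q_n$. Moreover $Q\sim\lambda^{3/2}/3$ at infinity.

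For constant vectors $\xi,\xi'$, equal to $B\rho,B\rho'$ at the point considered, set
$$\Psi=\partial_\xi\partial_{\xi'}P-\partial_\lambda(R_\xi R_{\xi'}\dot P)=(\partial_\xi R_{\xi'}-R_\xi\dot R_{\xi'})\dot P.$$
The first expression shows that $\oint_n\Psi\,d\lambda=0$. By (15), it also shows that
$$Q\Psi=-\frac{H''(\xi,\xi')}{48\lambda}+O(\lambda^{-2}).$$
The second shows that $\Psi$ changes sign across each cut, and has at most inverse square-root singularities at the endpoints.

Hence $Q\Psi$ extends holomorphically across $(-\infty,\lambda_0]$. Likewise $(Q-Q_n)\Psi$ is meromorphic near $G_n$, with $\mu_n$ as its only possible pole. Cauchy's theorem gives
$$-\tfrac1{48}H''(\xi,\xi')=\sum_n\operatorname{res}_{\mu_n}(Q-Q_n)\Psi.$$

Compute each residue with the branches continued from the upper half-plane. The term $\partial_\xi\partial_{\xi'}P$ is regular at $\mu_n$. Integrating the other term by parts, and using $\dot P=i\dot y$, we find that the residue is
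$$\operatorname{res}_{\mu_n}\Lambda R_\xi R_{\xi'}\dot P^2=e_n\,\ddot y(\mu_n)^2\rho_n\rho_n'.$$
Thus (20) holds with $c_n=48e_n\ddot y(\mu_n)^2$. The lower bound follows from (17) and (21). ∎

As all gaps close, this formula gives the known value $H''=-6\,\mathrm{Id}$.

### 5.2 Proof of Proposition 9

Write $W=W(\ell)$, $J=\operatorname{supp}\ell$, $f=\ell\cdot\omega$ and $f_n=\partial f/\partial I_n$. Put
$$\eta=\sum_nI_n|f_n|,\qquad\iota=\min_{n\le3d}I_n,\qquad\rho=B^{-1}\ell.$$
Testing $df$ on the vector with coordinates $\frac12\operatorname{sgn}(f_n)z_n$ shows that $\eta\lesssim\|\nabla f\|_{-1}$. So it suffices to bound $\eta$ from below. By (19), $\sum|\rho_m|\le\pi W$.

By (20), $-c_m\rho_m=\sum_nB_{nm}f_n$. With (18), this gives $I_m|\rho_m|\lesssim m\eta$. For $m\notin J$, the equation $(B\rho)_m=0$ also gives $|\rho_m|\lesssim I_mW/m$. Multiplying the two bounds,
$$|\rho_m|\lesssim(\eta W)^{1/2}\qquad(m\notin J). \tag{22}$$

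Let $F(x)=\sum_{m\in J}\rho_m(x-\mu_m)^{-2}$. For $n\notin J$, (18) and the mean value theorem give a point $x_n\in G_n$ with
$$I_nF(x_n)=-\sum_{m\in J}B_{nm}\rho_m=\sum_{m\notin J}B_{nm}\rho_m.$$
The row sums of $|B|$ are bounded. Choose a set $J'\subset\{1,\dots,3d\}\setminus J$ with $2d-1$ elements. By (22), $|F(x_n)|\lesssim(\eta W)^{1/2}/\iota$ for $n\in J'$.

The function $F(x)\prod_{j\in J}(x-\mu_j)^2$ is a polynomial of degree at most $2d-2$. Lagrange interpolation gives, for $m\in J$,
$$\rho_m=\sum_{n\in J'}F(x_n)\,\frac{\prod_{j\in J}(x_n-\mu_j)^2}{\prod_{j\in J\setminus\{m\}}(\mu_m-\mu_j)^2}\prod_{n'\in J'\setminus\{n\}}\frac{\mu_m-x_{n'}}{x_n-x_{n'}}.$$
Here $|x_n-\mu_j|\lesssim d^2j^2$ and $|x_n-x_{n'}|\gtrsim1$. Also $|\mu_m-\mu_j|\gtrsim|m^2-j^2|\ge m^2/(2j)$. The factor $m^{4d-4}$ from the last product cancels the one from the denominator. Therefore
$$|\rho_m|\le C^dd^{8d}\Big(\prod_{j\in J}j\Big)^6\frac{(\eta W)^{1/2}}\iota\lesssim W^{15}\frac{(\eta W)^{1/2}}\iota,$$
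because $C^dd^{8d}\lesssim(d!)^9$ and $d!\le\prod_{j\in J}j\le W$.

By (22), the last bound holds for every $m$. But $1\le\max|\ell_n|\lesssim\max|\rho_m|$. Hence $\eta\gtrsim\iota^2W^{-31}$. ∎

## 6. Proof of Theorem 2

For $a>0$, let $\mathcal G^a$ be the space of real mean-zero functions with $\sum e^{2a\sqrt{|n|}}|\hat q(n)|^2<\infty$. We use the theorem of Kappeler and Pöschel on subexponential weights [KP09], in the following case.

**(K3)** The map $\Phi$ is a real-analytic diffeomorphism of $\mathcal G^a$ onto $\{z:\sum ne^{2a\sqrt n}|z_n|^2<\infty\}$.

Let $\mathcal K$ be the set of functions (3) with $|g_n|,|g_n'|\le Rn$ for all $n$. It is compact in $\mathcal G^{3/2}$, and its probability tends to one as $R\to\infty$. We may therefore work on $\mathcal K$, with constants depending on $R,\sigma,q_*$.

**Lemma 11.** *Let $f$ be a real $C^2$ function on $H_0^1$, and let $b\ge1$. Suppose that on $\mathcal K$ its second derivative has norm at most $b$ and $\|\nabla f\|_{\mathcal G^1}\le b$. Then, for all $y\in\mathbb R$ and $\delta>0$,*
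$$\mathbb P\big(q\in\mathcal K,\ \|\nabla f(q)\|_{-1}\ge1/b,\ |f(q)-y|\le\delta\big)\le Cb^{13}\delta.$$

*Proof.* On this event, some Fourier coefficient of $\nabla f$ has modulus at least $c/b$. By the $\mathcal G^1$ bound, its index $n\geq1$ satisfies $e^{\sqrt n}\le Cb^2$, and in particular $n\le Cb$. So one of $\partial f/\partial g_n$ and $\partial f/\partial g_n'$ has modulus at least $cb^{-5}$.

Fix all the other Gaussian variables. The second derivative in the remaining variable is at most $Cb$. Divide $[-Rn,Rn]$ into $O(nb^6)$ intervals of length at most $c'b^{-6}$, with $c'$ small. If such an interval meets the event, the derivative has modulus at least $cb^{-5}/2$ throughout it. The interval then contributes measure $O(b^5\delta)$. Sum over the intervals and over $n\le Cb$. ∎

**Step 1: lower bounds for the actions.** Take $f=\operatorname{Re}z_m$, whose second derivative is bounded on $\mathcal K$ uniformly in $m$. Let $\mathbf e_m$ be the $m$-th unit sequence. Since $\Phi$ is canonical, $\partial_x\nabla f=\pm d\Phi^{-1}[i\mathbf e_m]$. By (K3), $\|\nabla f\|_{\mathcal G^1}\le Cm^{1/2}e^{\sqrt m}$. Since $df[d\Phi^{-1}\mathbf e_m]=1$, we also have $\|\nabla f\|_{-1}\ge cm^{-3/2}$.

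Apply Lemma 11 with $b=Ce^{2\sqrt m}$, $y=0$ and $\delta=\gamma e^{-m}$. The probabilities sum over $m$ to $O(\gamma)$. Hence, almost surely, there is $c_0>0$ with
$$I_m\ge c_0e^{-2m}\qquad\text{for all }m. \tag{23}$$
It suffices to work on the event (23) for a fixed $c_0$.

**Step 2: small divisors.** Take $f=\ell\cdot\omega$ and $W=W(\ell)$. By (K2), the second derivative of $f$ is $O(W^3)$ on compact subsets of $H_0^1$.

The function $f$ depends on $z_m$ only through $|z_m|$, so its gradient in $z_m$ vanishes at $z_m=0$. On $\mathcal K$ that gradient is therefore at most
$$CW^3m^3|z_m|\le CW^3m^3e^{-3\sqrt m/2}.$$
Transporting the Hamiltonian vector field of $f$ by (K3), we get $\|\nabla f\|_{\mathcal G^1}\le CW^3$.

On the event (23), Proposition 9 and $d!\le W$ give
$$\|\nabla f\|_{-1}\gtrsim W^{-31}e^{-12d}\gtrsim W^{-32}.$$
Lemma 11 with $b=CW^{32}$ now yields, uniformly in $y$,
$$\mathbb P\big(q\in\mathcal K,\ (23)\text{ holds},\ |\ell\cdot\omega(q)-y|\le\delta\big)\le CW(\ell)^{416}\delta. \tag{24}$$

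For fixed ends, take $y=0$ and $\delta=\gamma W(\ell)^{-418}$. The sum over $\ell\ne0$ is $O(\gamma)$. Letting $\gamma\to0$ proves the Diophantine condition almost surely, with $\nu=418$.

For the periodic chain, write $\ell\cdot\omega(u_0)=\ell^+\cdot\omega(u_0^+)+\ell^-\cdot\omega(u_0^-)$, and restrict both components to their good events. At least one of $\ell^\pm$ is nonzero. Condition on the other component of $u_0$ and apply (24). Since $W(\ell^\pm)\le W(\ell)$, the same summation completes the proof. ∎
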